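\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\gal}[1]{\Gamma_{#1}}
\newcommand{\bs}{\backslash}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\Gad}{G^{\mathrm{ad}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
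\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title[Motivic lifting for abelian motives]{Motivic lifting for abelian motives, and Shimura varieties beyond abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field. We prove Patrikis's motivic analogue of Tate's lifting theorem, for all groups, for every motive over $F$ that is potentially built from abelian varieties. The lifts lie in general outside the category generated by abelian varieties. We obtain them by attaching a canonical motive, in Andr\'e's sense, to every polarizable Hodge structure whose adjoint Mumford--Tate datum is of abelian type. It follows that the corresponding Shimura varieties, including infinite families that are not of abelian type, parametrize motives, and that Gross's half-spin variations of Calabi--Yau type are motivic. The varieties carrying the new motives come from the geometric Langlands correspondence.
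\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Introduction}
Let $F \subset \CC$ be a number field and $\gal{F}$ its absolute Galois group. Call a surjection $H' \to H$ of linear algebraic groups a \textit{central torus quotient} if its kernel is a central torus. Tate proved that $H^2(\gal{F}, \Q/\Z)=0$, and as a result every $\ell$-adic representation of $\gal{F}$ in $H$ lifts to $H'$. In \cite{Pat}, Patrikis studies when a geometric representation has a geometric lift. He then conjectures (\cite[Conjecture 4.3.1]{Pat}) that representations of the motivic Galois group $\mc{G}_F$ behave in the same way: they should lift over imaginary fields, and over totally real fields the only obstruction should be a parity condition on Hodge numbers. For $\mr{GSpin} \to \mr{SO}$ and the second cohomology of a K3 surface, the lift is given by the Kuga--Satake abelian variety. Over $\Fb$, the conjecture is closely tied to Serre's question (\cite[\S 8]{Ser}) whether the motivic Galois group has simply connected derived group.

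The evidence in \cite{Pat} concerns \textit{abelian} motives, those in the Tannakian category generated by abelian varieties. It covers potentially CM motives, and the spin lifts of $H^2$ of abelian varieties and of many hyperk\"ahler varieties. Further examples were later found using rigid local systems (\cite{Pat2}). But the conjecture has remained open for abelian motives in general, for a structural reason: the lifts need not be abelian. By work of Satake and Deligne (\cite{Sat}, \cite[\S 2.3]{Del79}), the Mumford--Tate group of an abelian variety can have factors of type $D^{\mathbb{H}}$, with real forms $\mr{SO}^*(2n)$, while no abelian motive realizes their simply connected covers. Thus the Galois lifts constructed by Wintenberger \cite{Win} cannot all be explained by abelian varieties; see Noot \cite{Noo}.

We construct the missing motives and prove the conjecture for all abelian motives. As in \cite{Pat}, motives are those of Andr\'e \cite{And}.

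\begin{thm}\label{liftintro}
Let $H' \to H$ be a central torus quotient over $\Qb$, and let $\rho \colon \mc{G}_{F, \Qb} \to H$ be a homomorphism whose restriction to $\mc{G}_{\Fb}$ factors through the group of abelian motives.
\begin{enumerate}
\item If $F$ contains an imaginary CM field, or if $F= \Q$, then $\rho$ lifts to $H'$.
\item For any $F$, every geometric lift of the $\ell$-adic realization $\rho_\ell$ is the realization of a lift of $\rho$. In particular, $\rho$ lifts if and only if $\rho_\ell$ has a geometric lift.
\end{enumerate}
\end{thm}

For totally real $F$, part (2) and the Galois results of \cite[\S 3.2]{Pat} give the conjectured parity criterion. The word `imaginary' in the conjecture has to be read as in part (1); see Remark \ref{parity}.

Theorem \ref{liftintro} comes from a statement about Hodge structures. Call a polarizable $\Q$-Hodge structure $V$ \textit{abelian} if it is the realization of an abelian motive, and \textit{pre-abelian} if the Lie algebra of its Mumford--Tate group $\MT(V)$ is an abelian Hodge structure.

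\begin{thm}\label{hodgeintro}
There is a fully faithful tensor functor $V \mapsto M(V)$ from pre-abelian Hodge structures to motives over $\CC$, such that $M(V)$ has Hodge realization $V$. Call the objects of its essential image pre-abelian motives. Then:
\begin{enumerate}
\item Abelian motives are pre-abelian, and the class of pre-abelian motives is stable under $\Aut(\CC)$.
\item Let $k \subset \CC$ be algebraically closed. The Tannakian group $\mc{P}_k$ of the pre-abelian motives defined over $k$ is connected, its derived group is simply connected, and its abelianization is the Serre group.
\end{enumerate}
\end{thm}

So Serre's question has a positive answer on a category containing all abelian motives. Full faithfulness says that every Hodge class on a pre-abelian motive is motivated, hence absolutely Hodge.

In \cite{Del79}, Deligne proposed that Shimura varieties with rational weight should be moduli spaces of motives. Milne \cite{Mil} established this for Shimura varieties of abelian type, and as far as we know it had not been established for any other. We remove all restrictions on the derived group.

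\begin{thm}\label{shimuraintro}
Let $(G, \mathbf{X})$ be a Shimura datum whose adjoint datum is of abelian type. Assume that the weight $w$ is defined over $\Q$ and that $h(i)$ induces a Cartan involution of $G/w(\mathbb{G}_m)$. Let $E$ be the reflex field, and let $K$ be a neat level.
\begin{enumerate}
\item The variation of Hodge structure on $\Sh_K(\CC)$ attached to any rational representation of $G$ is, \'etale locally, the realization of a family of motives.
\item The resulting map from $\Sh_K(\CC)$ to isomorphism classes of motives with $G$-structure and level $K$ structure is injective. It is $\Aut(\CC/E)$-equivariant for the canonical model.
\end{enumerate}
\end{thm}

In particular, Gross's variations of Calabi--Yau type on the quaternionic tube domains are motivic (Example \ref{gross}).

The proof has three steps. First (\S \ref{automorphic}) we show that the local systems in question occur in the cohomology of some family of varieties. We restrict to a projective curve and use the geometric Langlands correspondence. The closest earlier work is F{\ae}rgeman's proof \cite{Fae} that rigid local systems on curves are of geometric origin, and we follow its outline. There the local system is an isolated point of its moduli stack, so it cuts out a direct summand of a delta sheaf on the stack of bundles. Our local systems are not rigid on the curve. We isolate them instead by means of their adjoint local systems, which do come from abelian varieties. The operator we use is a Rankin--Selberg form of the averaging functor of \cite{FGV}, and a finite relative of Beilinson's spectral projector (see \cite{AGKRRV}).

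This does not yet produce the motives, since a local system may occur with an unknown multiplicity space. The second step (\S \ref{transport}, \S \ref{cocycle}) uses the family only to compare fibers. That is enough to transport a lift from a CM point to any other point, in the spirit of Deligne's and Andr\'e's deformation arguments.

The motivic Galois group over $\CC$ is not known to be connected, so the result could depend on the CM point. The third step (\S \ref{special}) shows that it does not. This is what makes the construction canonical and allows descent to $F$. It uses an enlargement of the totally real field, an idea from the work of Borovoi and Milne on conjugation of Shimura varieties (see \cite{Mil83}).

We do not prove the conjecture for arbitrary motives; see \S \ref{coda}.

\subsection{What is assumed of the reader: background references}\label{background}
Apart from the theory of Shimura varieties (\cite{Del71}, \cite{Del79}) and Theorem \ref{GL} below, we use the following results.

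\subsubsection*{Motives}
For $k \subset \CC$, Andr\'e's category $\mc{M}_k$ is semi-simple and Tannakian, and $\mc{G}_k$ denotes its group for the Betti realization. If $k$ is algebraically closed, $\mc{G}_{\CC} \to \mc{G}_k$ is surjective. There is an exact sequence $1 \to \mc{G}_{\Fb} \to \mc{G}_F \to \gal{F} \to 1$, with a section $s_\ell \colon \gal{F} \to \mc{G}_F(\Q_\ell)$, and $\rho_\ell= \rho \circ s_\ell$ is always geometric (\cite[\S\S 2.5, 4.6]{And}, \cite[\S 4.1]{Pat}).

Hodge classes on abelian varieties are motivated (\cite[Th\'eor\`eme 0.6.2]{And}). So if $\mc{A}$ denotes the quotient of $\mc{G}_{\CC}$ attached to abelian motives, a homomorphism from $\mc{A}$ to a $\Q$-group is determined by its Hodge realization.

Polarizable Hodge structures with commutative Mumford--Tate group are abelian, and their Tannakian group is the Serre group $\mc{S}$. The motives over $F$ that become CM over $\Fb$ have as group the Taniyama group $\mc{T}_F$. The $\ell$-adic realization is a bijection from characters of $\mc{T}_F$ to geometric characters of $\gal{F}$ (\cite[Chapter IV]{DMOS}, \cite[\S 2.3]{Pat}).

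\subsubsection*{Monodromy}
For a smooth projective family $Y \to U$, the algebraic monodromy group of the cohomology has semi-simple identity component. Its invariants in $H^*(Y_u)$ are the image of $H^*(\overline{Y})$, for any smooth compactification $\overline{Y}$ (\cite[\S\S 4.1, 4.2]{Hodge2}).

\subsubsection*{Geometric origin}
A bounded complex of regular holonomic $D$-modules is \textit{of geometric origin} if each simple constituent of its cohomology is, on a dense open subset of its support, a direct summand of some $R^if_* \CC$ with $f$ smooth projective. This class is closed under cones and direct summands. It is stable under the six operations (\cite[\S 6.2]{BBD}, \cite[\S 5]{Fae}). On a stack we test the condition on smooth charts of finite type.

\subsection{Notation}
We fix an embedding $\Qb \subset \Qlb$, and abbreviate $\mc{G}= \mc{G}_{\CC}$. The Hodge realization is a homomorphism $h \colon \bS \to \mc{G}_{\RR}$. For a connected reductive group $G$, we write $\Gad$ for the adjoint group and $\Gsc$ for the simply connected cover of the derived group. We suppress the map $\Gsc \to G$ in formulas. The base $U$ of a family is always smooth, connected and quasi-projective. Finally, $\Q^{cm} \subset \Qb$ is the union of all CM fields, and $F_{cm}= F \cap \Q^{cm}$.

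\section{Foundations \& examples}
\subsection{Review of abelian type}
\begin{defn}
A \textit{datum} $(G, X)$ consists of a connected reductive $\Q$-group $G$ and a $\Gsc(\RR)$-conjugacy class $X$ of homomorphisms $h_x \colon \bS \to G_{\RR}$, such that:
\begin{itemize}
\item the weight $w$ is central and defined over $\Q$, and $h_x(i)$ induces a Cartan involution of $G/w(\mathbb{G}_m)$;
\item $(\Gad, X)$ is a connected Shimura datum of abelian type, possibly trivial.
\end{itemize}
A morphism of data is a homomorphism $G_1 \to G_2$ carrying $X_1$ into $X_2$. A point $y \in X$ is \textit{special} if $h_y$ factors through a $\Q$-torus. Special points are dense in $X$.
\end{defn}

For a neat arithmetic subgroup $\Gamma \subset \Gsc(\Q)$, the quotient $S= \Gamma \bs X$ is a smooth quasi-projective variety with fundamental group $\Gamma$. A representation $W$ of $\Gsc$ gives a local system $L_W$ on $S$.

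For small $\Gamma$, the variation of Hodge structure $\Lie \Gad$ is a direct summand of $\End(H^1)$ for an abelian scheme over $S$. We therefore have homomorphisms
\[
\rho_x^{\mr{ad}} \colon \mc{G} \to \mc{A} \to \Gad \qquad (x \in X),
\]
and every representation of $G$ is a pre-abelian Hodge structure at every $x$. Conversely, if $V$ is pre-abelian, then $\MT(V)^{\mr{ad}}$ is a factor of the adjoint Mumford--Tate group of an abelian variety. So $\MT(V)$, with the conjugacy class of its Hodge homomorphism, is a datum. Since $\MT(V \oplus V') \subset \MT(V) \times \MT(V')$, pre-abelian Hodge structures form a Tannakian category.

\begin{prop}[{\cite[2.3.7--2.3.10]{Del79}}]\label{classification}
Let $(G, X)$ be a datum with $G$ adjoint and $\Q$-simple. At least one of the following holds.
\begin{enumerate}
\item (Types $A$, $B$, $C$, $D^{\RR}$.) For small $\Gamma$ there is an abelian scheme over $S$ whose $H^1$ is $L_W$ for a faithful representation $W$ of $\Gsc$.
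\item (Type $D^{\mathbb{H}}$.) $G= \Res_{F_0/\Q} \mr{SO}(V)^{\mr{ad}}$, where $F_0$ is totally real and $V$ is a non-degenerate skew-Hermitian space of dimension $n \geq 4$ over a quaternion $F_0$-algebra $D$. At each real place $v$, either $D_v$ is the Hamilton algebra and $\mr{SO}(V_v)= \mr{SO}^*(2n)$, or $\mr{SO}(V_v)$ is compact. The first alternative occurs at least once.
\end{enumerate}
Conversely, every connected Shimura datum of the shape (2) with $n \geq 3$ is of abelian type.
\end{prop}

\begin{eg}\label{gross}
On the tube domain of $\mr{SO}^*(4m)$, one of the half-spin representations gives Gross's canonical variation of Calabi--Yau type \cite{Gro}. It has weight $m$ and Hodge numbers $\binom{2m}{0}, \binom{2m}{2}, \ldots, \binom{2m}{2m}$. For $m=3$ these are $1, 15, 15, 1$. For $m \geq 3$ its very general fiber is not abelian. Zhang \cite{Zha} raises the problem of realizing it motivically, and realizes a factor of its symmetric square. By Theorem \ref{shimuraintro}, any $\Q$-form of this variation is, over a dense Zariski open set, a direct summand of a Tate twist of the cohomology of a smooth projective family.
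\end{eg}

\subsection{Motivated cycles in families}\label{transport}
A \textit{family of motives} $\mc{N}$ over a complex variety $U$ is a finite direct sum of Tate twists of the cohomology of smooth projective families over $U$, cut by a flat idempotent that is motivated on every fiber. Write $N$ for the underlying $\Q$-local system and $\rho_u^{\mc{N}} \colon \mc{G} \to \mr{GL}(N_u)$ for the fiber at $u$. For any local system $L$, let $\Pi_u(L) \subset \mr{GL}(L_u)$ be its algebraic monodromy group. We use the same letter for a path and for parallel transport along it.

The next lemma is a group-theoretic form of Andr\'e's deformation theorem (\cite[\S 5.1]{And}).

\begin{lemma}\label{deform}
The group $\rho_u^{\mc{N}}(\mc{G})$ normalizes $\Pi_u(N)$. For a path $\gamma$ from $u$ to $u'$, the morphism of schemes
\[
t_\gamma \colon g \mapsto \gamma^{-1} \rho_{u'}^{\mc{N}}(g)\, \gamma \, \rho_u^{\mc{N}}(g)^{-1}
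\]
takes values in $\Pi_u(N)$.
\end{lemma}
\proof
Put $\Pi= \Pi_u(N)$. Any tensor construction $T$ on $\mc{N}$ is a family of motives, cut out of the cohomology of smooth projective families $Y \to U$. The monodromy invariants in $H^*(Y_u)$ are the image of the morphism of motives $H^*(\overline{Y}) \to H^*(Y_u)$, whose kernel is independent of $u$. So $T_u^{\Pi}$ is a submotive of $T_u$, and parallel transport on it is a morphism of motives. In other words, $\rho_u^{\mc{N}}(g)$ preserves $T_u^\Pi$, and $t_\gamma(g)$ fixes it pointwise. The reductive group $\Pi$ is the pointwise stabilizer of all the spaces $T_u^\Pi$, and both claims follow.
\endproof

The important point for us is that $t_\gamma$ depends only on the local system. Call a $\Q$-local system \textit{locally motivic} if, \'etale locally on $U$, it is a direct summand of the local system of a family of motives. We do not ask that the projector be motivated, or even Hodge.

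\begin{lemma}\label{t}
For $L$ locally motivic and $\gamma$ a path starting at $u$, there is a morphism of $\Q$-schemes $t_\gamma(L) \colon \mc{G} \to \Pi_u(L)$, depending only on the homotopy class of $\gamma$, such that:
\begin{enumerate}
\item if $L$ underlies a family of motives, $t_\gamma(L)$ is the morphism of Lemma \ref{deform};
\item $t_\gamma$ commutes with all morphisms of local systems, and with pull-back along all morphisms $U' \to U$;
\item $t_{\gamma' \gamma}= (\gamma^{-1} t_{\gamma'} \gamma) \cdot t_\gamma$ for composable paths.
\end{enumerate}
\end{lemma}
\proof
Suppose first that $L$ is a summand of $N$ over all of $U$. Define $t_\gamma(L)$ by restricting $t_\gamma(N) \in \Pi_u(N)$ to $L_u$. If $L'$ is a summand of $N'$, then $t_\gamma(N) \oplus t_\gamma(N')$ lies in $\Pi_u(N \oplus N')$, so it commutes with every flat map $L \to L'$. This proves independence of $N$ and compatibility with morphisms. The other properties are clear from the formula.

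In general, suppose $\gamma$ lifts to an \'etale $U' \to U$ over which $L$ is such a summand, and define $t_\gamma(L)$ using the lift. Two choices give the same answer, by pull-back to a component of $U' \times_U U''$. Subdivide an arbitrary path into pieces of this kind and use (3). Subdividing homotopies shows that the result is well defined.
\endproof

\section{Lifting local systems}\label{automorphic}
\subsection{The automorphic side}
Let $C$ be a smooth projective connected complex curve, and let $\mathsf{G}$ be a simple, simply connected complex group with Lie algebra $\mf{g}$. Let $\LS$ be the derived stack of $\mathsf{G}$-bundles with connection on $C$. It is quasi-smooth. Let $\Bun$ be the stack of bundles for the dual group, and write $D(\cdot)$ for derived categories of $D$-modules. For a point $\sigma$ of $\LS$ and a representation $W$ of $\mathsf{G}$, let $W_\sigma$ be the associated connection on $C$.

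\begin{thm}[\cite{Gai}, \cite{GLC}, \cite{AGKRRV}]\label{GL}
\hfill
\begin{enumerate}
\item The monoidal category $\QCoh(\LS)$ acts on $D(\Bun)$; denote the action by $\star$. The Hecke functor
\[
\mr{H}_W \colon D(\Bun) \to D(\Bun \times C)= D(\Bun) \otimes D(C)
\]
is, up to shift, the action of the tautological object $\mc{E}_W \in \QCoh(\LS) \otimes D(C)$, whose fiber at $\sigma$ is $W_\sigma$.
\item For irreducible $\sigma$ there is a non-zero holonomic object $\mc{F}_\sigma \in D(\Bun)$ such that $P \star \mc{F}_\sigma \cong P|_\sigma \otimes \mc{F}_\sigma$ for all $P \in \QCoh(\LS)$.
\end{enumerate}
\end{thm}

Part (1) is the spectral action of Drinfeld and Gaitsgory (\cite[\S 4.5]{Gai}). In part (2), $\mc{F}_\sigma$ corresponds to the skyscraper $\sigma_* \CC$ under the equivalence of \cite{GLC}. It is holonomic because its singular support is nilpotent (\cite{AGKRRV}).\footnote{A choice of theta characteristic identifies the half-twisted $D$-modules of \cite{GLC} with ordinary ones.}

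\begin{prop}\label{curve}
Suppose that $\sigma$ has Zariski-dense monodromy and that $\mf{g}_\sigma$ is of geometric origin. Then $W_\sigma$ is of geometric origin for every representation $W$ of $\mathsf{G}$.
\end{prop}
\proof
Call a perfect complex $P$ on $\LS$ \textit{good} if $P \star (\cdot)$ preserves geometric origin. Tensor products and direct summands of good complexes are good. Let
\[
Q= R\Gamma_{\mr{dR}}(C, \mc{E}_{\mf{g}} \otimes \mf{g}_\sigma),
\]
normalized so that its fiber at $\sigma'$ has cohomology $H^i(C, \mf{g}_{\sigma'} \otimes \mf{g}_\sigma)$ in degree $i$. It is perfect because $C$ is proper. It acts by applying $\mr{H}_{\mf{g}}$, tensoring with $\mf{g}_\sigma$, and pushing forward along $C$. A Hecke functor is composed of a pull-back, a tensor product with the intersection complex of a Schubert variety, and a proper push-forward. Hence Hecke functors preserve geometric origin, and $Q$ is good. So is its symmetric power $\Sym^d Q$. Take $d > (2g_C-2)(\dim \mf{g})^2$, where $g_C$ is the genus.

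We determine the support of $\Sym^d Q$. The local system $\mf{g}_\sigma$ is irreducible, and $\mf{g}_{\sigma'}$ has the same rank. Both are self-dual. If they are not isomorphic, then $Q|_{\sigma'}$ is a vector space of dimension $(2g_C-2)(\dim \mf{g})^2$ placed in degree one. Its $d$-th symmetric power is a $d$-th exterior power, which vanishes.

Suppose they are isomorphic. An isomorphism conjugates the algebraic monodromy group $\mathsf{G}^{\mr{ad}}$ of $\mf{g}_\sigma$ into $\mathsf{G}^{\mr{ad}}$, hence onto it. So $\sigma'$ is obtained from $\sigma$ by applying an automorphism of $\mathsf{G}$ and twisting by a homomorphism from $\pi_1(C)$ to the center. Up to isomorphism there are finitely many such $\sigma'$. Each has finite automorphism group, so none lies in the closure of another. Finally, $\sigma$ belongs to the support, because $H^0(Q|_\sigma) \neq 0$. It follows that $\Sym^d Q$ has a direct summand $P$ whose support is exactly the closed point $\sigma$. This $P$ is good, and $P|_\sigma \neq 0$.

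Choose a $\CC$-point $b$ of $\Bun$ with $b^! \mc{F}_\sigma \neq 0$. The sheaf $\delta= b_! \CC$ is of geometric origin, hence so is $\mc{F}= P \star \delta$. Moreover $\mc{F} \neq 0$, because
\[
R\Hom(\mc{F}, \mc{F}_\sigma)= R\Hom(\delta, P^\vee \star \mc{F}_\sigma)= (P|_\sigma)^\vee \otimes b^! \mc{F}_\sigma \neq 0.
\]

Now let $W$ be irreducible. At any point of $C$, the identity functor is a summand of the composite of the Hecke functors for $W$ and $W^\vee$. So $\mr{H}_W(\mc{F}) \neq 0$. Being holonomic, it has a non-zero $!$-restriction $\mc{K}$ to some curve $\{b'\} \times C$. The complex $\mc{K}$ is of geometric origin.

It remains to see that every simple constituent of $\mc{K}$ is $W_\sigma$. The complex $P$ has bounded coherent cohomology supported at $\sigma$. It is therefore an iterated extension of shifts of representations of the finite group $\Aut(\sigma)$, and so it lies in the thick subcategory generated by $\sigma_* \CC$. By the projection formula,
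\[
\mr{H}_W(\sigma_* \CC \star \delta) \cong (\sigma_* \CC \star \delta) \boxtimes W_\sigma
\]
up to shift. Hence $\mc{K}$ lies in the thick subcategory of $D(C)$ generated by the tensor product of $W_\sigma$ with a complex of vector spaces. Since $W_\sigma$ is simple, the claim follows.
\endproof

\subsection{Local systems on Shimura varieties}
\begin{thm}\label{locmot}
Let $(G, X)$ be a datum and $W$ a rational representation of $\Gsc$. Then $L_W$ is locally motivic on $S= \Gamma \bs X$.
\end{thm}
\proof
The property is insensitive to shrinking $\Gamma$, and is preserved by pull-backs, tensor constructions and summands. We may therefore assume that $G$ is adjoint and $\Q$-simple. By Proposition \ref{classification}, we may assume it has type $D^{\mathbb{H}}$.

It is enough to find one non-empty \'etale $U \to S$ over which $L_W$ is a summand of the cohomology of a smooth projective family. Indeed, given $x \in X$, real approximation provides $q \in \Gsc(\Q)$ such that $qx$ lies over the image of $U$. Put $\Gamma'= \Gamma \cap q^{-1} \Gamma q$. The pull-backs of $L_W$ under the two finite \'etale maps $1, q \colon \Gamma' \bs X \to S$ are isomorphic, so we obtain an \'etale neighborhood of the image of $x$ with the same property.

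By semi-simplicity of monodromy we may use complex coefficients. Taking tensor products, it then suffices to treat $L= L_W$ for an irreducible representation $W$ of one simple factor $\mathsf{G}$ of $\Gsc_{\CC}$.

The Baily--Borel boundary of $S$ has codimension at least two (\cite[3.15]{BB}). So a general one-dimensional linear section of the compactification is a smooth projective curve in $S$. By the Lefschetz theorem its fundamental group surjects onto $\Gamma$, which is Zariski dense in $\Gsc$. Let $\mc{C} \to T$ be the family of these curves, where $T$ is open in a Grassmannian. The variety of triples (linear space, two distinct points of $S$ on it) is a Grassmann bundle over the complement of the diagonal in $S \times S$. Hence $\mc{C} \times_T \mc{C} \to S \times S$ is dominant. The adjoint local system comes from an abelian scheme, so Proposition \ref{curve} shows that $L$ is of geometric origin on every $\mc{C}_t$.

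Take $t$ generic over a countable algebraically closed field of definition of $\mc{C} \to T$, and spread out a family realizing $L$ on an open subset of $\mc{C}_t$. We obtain a dominant map $T' \to T$, an open subset $\mc{U} \subset \mc{C}_{T'}$ whose complement is finite \'etale over $T'$, and a smooth projective $f \colon Y \to \mc{U}$. On one fiber of $\pi \colon \mc{U} \to T'$, the local system $R= R^if_* \CC$ contains $L$.

Then $\mc{W}= \pi_* \mc{H}om(L, R)$ is a non-zero local system on $T'$. The map $L \otimes \pi^* \mc{W} \to R$ is injective because $L$ is irreducible on the fibers, and it splits because $R$ is semi-simple. The trivial local system is a summand of $\mc{W} \otimes \mc{W}^\vee$. So on $\mc{U} \times_{T'} \mc{U}$,
\[
p_1^* L \otimes p_2^* L^\vee \quad \text{is a direct summand of} \quad p_1^* R \otimes p_2^* R^\vee.
\]
Choose $s \in S$ such that the preimage of $S \times \{s\}$ in $\mc{U} \times_{T'} \mc{U}$ dominates $S$. Inside it, choose a locally closed subvariety $U$ that is \'etale over $S$. On $U$ the factor $p_2^* L^\vee$ is constant, so $U$ has the required property.
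\endproof

\section{Motivic lifting}
\subsection{Transport of lifts}\label{cocycle}
Let $(G, X)$ be a datum and let $x, y \in X$. Let $\gamma$ be the image in $S$ of a path from $y$ to $x$. Its homotopy class is unique because $X$ is contractible. We trivialize each $L_W$ over $X$. For faithful $W$, the monodromy group of $L_W$ lies in $\Gsc$, so Theorem \ref{locmot} and Lemma \ref{t} give a morphism of $\Q$-schemes
\[
c_{x,y}= t_\gamma(L_W) \colon \mc{G} \to \Gsc.
\]
Applying Lemma \ref{t}(2) to $W \oplus W'$ shows that $t_\gamma(L_{W'})$ is the action of $c_{x,y}$, for every representation $W'$. The same lemma shows that $c_{x,y}$ is independent of $W$ and $\Gamma$, that it is functorial for morphisms of data, and that
\[
c_{x,z}= c_{x,y} \cdot c_{y,z}, \qquad \rho_x^{\mr{ad}}= c_{x,y} \cdot \rho_y^{\mr{ad}}.
\]

\begin{prop}\label{move}
Let $\rho \colon \mc{G} \to G$ be a homomorphism lifting $\rho_y^{\mr{ad}}$.
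\begin{enumerate}
\item For every $x$, the product $c_{x,y} \cdot \rho$ is a homomorphism lifting $\rho_x^{\mr{ad}}$.
\item Over an \'etale neighborhood $U$ of the image of $y$ in $S$, there is a tensor functor from $\Rep(G)$ to families of motives. It sends $W$ to a family with local system $L_W$, whose fiber over $x$ is given by $c_{x,y} \cdot \rho$.
\end{enumerate}
\end{prop}
\proof
Choose $U$, a point $u \in U$ over $y$, and a family of motives $\mc{N}_0$ over $U$ whose local system contains $L_{W_0}$, for a faithful representation $W_0$ of $\Gsc$. Let $\mc{N}$ be the direct sum of $\mc{N}_0$ and the family of abelian motives $\Lie \Gad$. After passing to a finite cover, $\Pi= \Pi_u(N)$ is connected. Restriction to $W_0$ gives $p \colon \Pi \to \Gsc$, and $\Pi$ acts on $\Lie \Gad$ through $p$.

By Lemma \ref{deform}, $\mc{G}$ acts on $\Pi$ by conjugation. For $g \in \mc{G}(\CC)$, the two homomorphisms
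\[
p \circ \Int(\rho_u^{\mc{N}}(g)), \qquad \Int(\rho_y^{\mr{ad}}(g)) \circ p
\]
from $\Pi$ to $\Gsc$ agree in $\Gad$. They are equal because $\Pi$ is connected. Therefore
\[
\Pi \rtimes \mc{G} \to G, \qquad (\pi, g) \mapsto p(\pi) \rho(g)
\]
is a homomorphism.

The map $(\pi, g) \mapsto (\pi \rho_u^{\mc{N}}(g), g)$ embeds $\Pi \rtimes \mc{G}$ in $\mr{GL}(N_u) \times \mc{G}$. For a path $\gamma$ from $u$ to $u'$, it sends $(t_\gamma(g), g)$ to $(\gamma^{-1} \rho_{u'}^{\mc{N}}(g) \gamma, g)$. So $g \mapsto (t_\gamma(g), g)$ is a homomorphism. Its composite with the map to $G$ is $c_{x,y} \cdot \rho$. This proves (1) for any two points in a ball of $X$ that lifts to $U$. The general case follows by covering a path with such balls.

Every representation of $\Pi \rtimes \mc{G}$ is a summand of a tensor construction on $N_u$ and representations of $\mc{G}$. Equivariant maps between such tensor constructions are flat and motivated at $u$, hence motivated at every point by Lemma \ref{deform}. So representations of $\Pi \rtimes \mc{G}$ are families of motives over $U$, and (2) follows.
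\endproof

\subsection{Comparing special points}\label{special}
\begin{prop}\label{cmpoints}
If $y$ and $y'$ are special, then $c_{y', y}$ factors through $\mc{A}$.
\end{prop}
\proof
Write $y \sim y'$ when the conclusion holds. This is an equivalence relation, and it is preserved by morphisms of data. It depends only on the adjoint datum and can be checked on each $\Q$-simple factor. We argue by induction on the largest rank of a simple factor of $\Gad_{\CC}$, and may assume that $G$ is adjoint and $\Q$-simple.

In case (1) of Proposition \ref{classification}, Lemma \ref{t}(1) expresses $c_{y', y}$ in terms of the motives of two abelian varieties, and we are done. So assume we are in case (2).

We first enlarge $F_0$. For $F_1/F_0$ finite and totally real, the diagonal embeds $(G, X)$ in the datum defined by $V \otimes_{F_0} F_1$. This has the same rank, and the map on simply connected covers is injective. So it suffices to prove $y \sim y'$ there. Note that $D$ remains a division algebra.

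The homomorphism $h_y$ factors through a maximal torus $\Res_{F_0/\Q} T_0$. This torus centralizes $h_y$, so it is compact over $\RR$. Thus every complex conjugation acts by $-1$ on $X^\bullet(T_0)$, and after a totally real extension the whole Galois group acts through $\{\pm 1\}$. The pairs of opposite weights then decompose $V$ into an orthogonal sum of non-degenerate $D$-lines. After one more extension we may assume the same for $y'$.

For a non-degenerate $D$-line $l \subset V$, let $T_l \subset G$ be the image of $\Res_{F_0/\Q} \mr{SO}(l)$. This torus is compact over $\RR$. Its centralizer $G_l$ has adjoint group $\Res_{F_0/\Q} \mr{SO}(l^\perp)^{\mr{ad}}$. Let $X_l \subset X$ be the fixed locus of $T_l(\RR)$. For $x \in X_l$, the homomorphism $h_x$ commutes with $T_l$, so it factors through $G_l$.

The set $X_l$ is a single orbit of $G_l(\RR)^+$. Indeed, let $x, x' \in X_l$, and write $x'= \exp(\xi)x$ with $\xi$ in the non-compact part of the Cartan decomposition at $x$. Since $\xi$ is unique, it is fixed by $T_l$, so it lies in $\Lie G_l$. By the last sentence of Proposition \ref{classification}, $(G_l, X_l)$ is a datum, and its simple factors have rank $n-1$. By induction, any two special points of $X_l$ are equivalent.

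Each orthogonal decomposition $V= l_1 \oplus \cdots \oplus l_n$ gives a maximal torus $\prod T_{l_i}$ that is compact over $\RR$. Its fixed point in $X$ is special and lies in every $X_{l_i}$. By our choice of $F_0$, we have $y \in X_l$ and $y' \in X_{l'}$ for some non-degenerate lines $l$ and $l'$.

The space $l^\perp \cap l'^\perp$ has dimension at least $n-2$ inside the non-degenerate space $l^\perp$ of dimension $n-1$. Since $n \geq 4$, it is not totally isotropic, so it contains a non-degenerate line $l''$. Extend $l \oplus l''$ and $l' \oplus l''$ to orthogonal decompositions of $V$. We obtain special points $y_1 \in X_l \cap X_{l''}$ and $y_2 \in X_{l''} \cap X_{l'}$, and then $y \sim y_1 \sim y_2 \sim y'$.
\endproof

\subsection{Pre-abelian motives}
If $y \in X$ is special, then $h_y$ makes every representation of $G$ a CM Hodge structure. So there is a unique homomorphism $\rho_y \colon \mc{G} \to \mc{A} \to G$ with $\rho_y \circ h= h_y$.

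\begin{thm}\label{canonical}
For $x \in X$, the homomorphism $\rho_x= c_{x,y} \cdot \rho_y \colon \mc{G} \to G$ is independent of the special point $y$. It is functorial for morphisms of data, and $\rho_x \circ h= h_x$.
\end{thm}
\proof
The homomorphisms $(c_{x,y} \cdot \rho_y) \circ h$ and $h_x$ agree in $\Gad$. They also agree in the abelianization of $G$, where both equal $h_y$. They are therefore equal, as $\bS$ is connected.

If $y'$ is another special point, then $c_{y',y} \cdot \rho_y$ factors through $\mc{A}$ by Proposition \ref{cmpoints}. It has Hodge realization $h_{y'}$, so it equals $\rho_{y'}$. Hence $c_{x,y'} \cdot \rho_{y'}= c_{x,y} \cdot \rho_y$. Functoriality follows from that of $c_{x,y}$ and $\rho_y$.
\endproof

For a pre-abelian Hodge structure $V$, the theorem applied to $\MT(V)$ gives an action of $\mc{G}$ on $V$. This is the motive $M(V)$. Functoriality for the maps from $\MT(V \oplus V')$ to $\MT(V)$, $\MT(V')$ and $\MT(V \otimes V')$ shows that $M$ is a tensor functor. Its composite with the Hodge realization is the identity, so it is fully faithful. In particular, the motivic group of $M(V)$ is $\MT(V)$. For any datum and any representation $W$ of $G$, functoriality for $\MT(h_x) \subset G$ shows that $(W, \rho_x)= M(W, h_x)$.

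The following criterion recognizes pre-abelian motives.

\begin{lemma}\label{criterion}
Let $\mc{N}$ be a family of motives over $U$, all of whose Hodge structures are pre-abelian. If one fiber of $\mc{N}$ is a pre-abelian motive, then so is every fiber.
\end{lemma}
\proof
Let $(G, X)$ be the datum defined by the generic Mumford--Tate group. The monodromy group preserves a lattice, and a subgroup of finite index lies in the derived group of $G$ (\cite[Theorem 1]{And92}). After passing to a finite cover, it lies in the image of a neat $\Gamma \subset \Gsc(\Q)$. The period map $U \to \Gamma \bs X$ is algebraic by Borel's theorem \cite{Bor}, and $N$ is the pull-back of some $L_W$.

Let $u, u'$ be points of the universal cover of $U$, with periods $x, x'$. By Lemma \ref{t}, $\rho_{u'}^{\mc{N}}= c_{x', x} \cdot \rho_u^{\mc{N}}$. So $\rho_u^{\mc{N}}= \rho_x$ implies $\rho_{u'}^{\mc{N}}= \rho_{x'}$.
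\endproof

\begin{lemma}\label{descend}
Let $k \subset \CC$ be algebraically closed, and let $G' \to G$ have central kernel. If $\rho' \colon \mc{G} \to G'$ is a homomorphism whose composite to $G$ factors through $\mc{G}_k$, then $\rho'$ factors through $\mc{G}_k$.
\end{lemma}
\proof
Let $M'$ and $M$ be the motives given by faithful representations of $G'$ and $G$. Spread $M'$ out to a family over a $k$-variety $U$, with $M'$ as the fiber at a $k$-generic point, and add the constant family $M$. We may arrange that the finitely many motivated tensors defining the motivic group of $M' \oplus M$ spread out too, and that the algebraic monodromy group $\Pi$ is connected.

Then $\Pi$ lies in $G'$ and acts trivially on $M$, so it is commutative. It is also semi-simple, hence trivial. By Lemma \ref{deform}, $M'$ is isomorphic to the fiber at a $k$-point of $U$.
\endproof

\proof[Proof of Theorem \ref{hodgeintro}]
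The functor has been constructed. CM motives are pre-abelian by definition. Every abelian variety lies in a family with a CM fiber, so Lemma \ref{criterion} shows that abelian motives are pre-abelian.

Let $\tau \in \Aut(\CC)$, and let $M$ be a pre-abelian motive. The Lie algebra of its motivic group is an abelian motive $\mf{m} \subset \End(M)$. Its conjugate ${}^\tau \mf{m}$ is again abelian, and is the Lie algebra of the motivic group of ${}^\tau M$. It contains the Lie algebra of the Mumford--Tate group of ${}^\tau M$. So the Hodge structure of ${}^\tau M$ is pre-abelian.

By Proposition \ref{move}(2), $M$ is a fiber of a family $\mc{N}$ of pre-abelian motives over a variety \'etale over $S$. This family has a CM fiber. The conjugate ${}^\tau \mc{N}$ is a family of motives, since flatness of the projector can be checked $\ell$-adically. It has a CM fiber, and we have just seen that all its Hodge structures are pre-abelian. By Lemma \ref{criterion}, ${}^\tau M$ is a pre-abelian motive. This proves (1).

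The group $\mc{P}_k$ is an inverse limit of Mumford--Tate groups, so it is connected. Its commutative quotients correspond to CM Hodge structures, whose motives are defined over $\Qb$. So its abelianization is $\mc{S}$.

Finally, suppose $M(V)$ is defined over $k$. Let $(G, X)$ be the datum of $\MT(V)$, with $x \in X$ the given point. Choose a special point $y$, let $T= \MT(h_y)$, and put
\[
G'= \Gsc \rtimes T, \qquad h'_y= (1, h_y).
\]
The map $G' \to \Gad \times T$ is an isogeny, so the conjugacy class of $h'_y$ makes $G'$ a datum. Multiplication $G' \to G$ is a morphism of data. It has central kernel and is bijective on domains. Let $x'$ be the point over $x$.

By Theorem \ref{canonical}, $\rho_{x'}$ lifts $\rho_x$. By Lemma \ref{descend}, it factors through $\mc{P}_k$. Its image surjects onto $G$, so it contains $\Gsc$ and has derived group $\Gsc$. Thus the quotients of $\mc{P}_k$ with simply connected derived group are cofinal, which proves (2).
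\endproof

\proof[Proof of Theorem \ref{shimuraintro}]
Each connected component of $\mathbf{X}$ defines a datum, so (1) follows from Proposition \ref{move}(2) and Theorem \ref{canonical}.

A motive with $G$-structure is a tensor functor $\Rep(G) \to \mc{M}_{\CC}$. A level structure on it is a $K$-orbit of tensor trivializations of its finite ad\`elic realization. To $s= [x, a]$ we attach $\mathbf{M}(s)= (\rho_x, aK)$. This is well defined up to isomorphism, because functoriality gives $\rho_{qx}= q \rho_x q^{-1}$ for $q \in G(\Q)$. Conversely, the Betti realization of an isomorphism $\mathbf{M}([x, a]) \cong \mathbf{M}([x', a'])$ is an element of $G(\Q)$ carrying $(x, aK)$ to $(x', a'K)$. So the map is injective.

We must show that ${}^\tau \mathbf{M}(s) \cong \mathbf{M}(\tau s)$ for $\tau \in \Aut(\CC/E)$. The groups $\Aut(\CC/E(y))$, for $y$ special, generate $\Aut(\CC/E)$ by \cite[5.1]{Del71}. So we may assume that $\tau$ fixes some $E(y)$. At the points $[y, a]$, the claim is the case of tori, which is the main theorem of complex multiplication (\cite[\S 3]{Mil}). These points are Zariski dense by \cite[5.2]{Del71}.

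Let $U \to \Sh_K$ be \'etale, with $\mathbf{M}$ a family over $U$. Its conjugate is a variation of Hodge structure over ${}^\tau U$ with $G$-structure and level structure. Some of its fibers are classified by $\Sh_K$, so by connectedness all are. The classifying map ${}^\tau U \to \Sh_K$ is algebraic by \cite{Bor}. It agrees with ${}^\tau U \to {}^\tau \Sh_K= \Sh_K$ on a dense set, hence everywhere.

Thus ${}^\tau \mathbf{M}(s)$ and $\mathbf{M}(\tau s)$ have isomorphic Hodge realizations, compatibly with level structures. By Theorem \ref{hodgeintro}, both take values in pre-abelian motives, and the isomorphism is one of motives.
\endproof

\subsection{Arithmetic descent}
Let $\mc{P}_F$ be the group of the motives over $F$ that become pre-abelian over $\Fb$. A pre-abelian motive over $\Fb$ has a model over a finite extension of $F$. The induction of this model to $F$ becomes, over $\Fb$, a sum of conjugates of the given motive, and these are pre-abelian by Theorem \ref{hodgeintro}(1). So there is an exact sequence
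\[
1 \to \mc{P}_{\Fb} \to \mc{P}_F \to \gal{F} \to 1.
\]
By Theorem \ref{hodgeintro}(2), $\mc{P}_{\Fb}$ is the identity component, and the quotient of $\mc{P}_F$ by the derived group of $\mc{P}_{\Fb}$ is $\mc{T}_F$. From now on all groups are taken over $\Qb$. Conjugation in $\mc{T}_F$ gives an action of $\gal{F}$ on $X^\bullet(\mc{S})$.

\begin{lemma}\label{H1}
If $F_{cm}$ is imaginary, then $H^1(\gal{F}, X^\bullet(\mc{S}))=0$. If $F_{cm}$ is totally real of degree $d$, this group is the quotient of $(\Z/2)^d$ by the diagonal.
\end{lemma}
\proof
Let $B$ be the group of locally constant functions $\Hom(\Q^{cm}, \CC) \to \Z$, and let $B^+$ be the subgroup fixed by complex conjugation. Taking the infinity-type identifies $X^\bullet(\mc{S})$ with the group of $n \in B$ for which $n+ \bar{n}$ is constant, and $\gal{F}$ acts by translation (\cite[Chapters III, IV]{DMOS}). So the map $(n, w) \mapsto n + \bar{n} - w$ gives an exact sequence
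\[
0 \to X^\bullet(\mc{S}) \to B \oplus \Z \to B^+ \to 0.
\]
The middle term is a direct limit of permutation modules, so its $H^1$ vanishes. The desired group is therefore the cokernel on invariants. The invariants of $B$ are the functions on $\Hom(F_{cm}, \CC)$, and the result follows.
\endproof

\proof[Proof of Theorem \ref{liftintro}]
We prove the theorem for any $\rho$ that factors through $\mc{P}_F$, and our lifts will factor through $\mc{P}_F$ too. Let $Z$ be the kernel of $H' \to H$, and let $\mc{L}$ be the set of lifts of $\rho|_{\mc{P}_{\Fb}}$.

A central extension by a torus of a connected reductive group with simply connected derived group is split. Indeed, it splits uniquely over the derived group, and the quotient is an extension of tori. So $\mc{L}$ is non-empty by Theorem \ref{hodgeintro}(2). It is a torsor under $X^\bullet(\mc{S}) \otimes X_\bullet(Z)$.

The group $H$ acts on $H'$ by conjugation, so $\mc{P}_F$ acts on $\mc{L}$ by
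\[
g \cdot \lambda= \Int(\rho(g)) \circ \lambda \circ \Int(g)^{-1}.
\]
The subgroup $\mc{P}_{\Fb}$ acts trivially. Given $\lambda$, choose a finite-type quotient $Q$ of $\mc{P}_F$ such that $\rho$ factors through $Q$ and $\lambda$ factors through $Q^0$. Then $\pi_0(Q)$ is a finite quotient of $\gal{F}$, and the kernel of $\gal{F} \to \pi_0(Q)$ fixes $\lambda$. Thus $\gal{F}$ acts continuously on $\mc{L}$.

Suppose that $\lambda$ is fixed by $\gal{F}$. Its graph is then a normal subgroup of $Q \times_H H'$, and the quotient $Q'$ is a central extension of $\pi_0(Q)$ by $Z$. By Tate's theorem (\cite[Theorem 4]{Ser77}), $\gal{F} \to \pi_0(Q)$ lifts to a homomorphism $\gal{F} \to Q'$ with finite image. Since $Q \times_H H'= Q \times_{\pi_0(Q)} Q'$, we obtain a lift of $\rho$.

The obstruction to finding a fixed $\lambda$ lies in $H^1(\gal{F}, X^\bullet(\mc{S})) \otimes X_\bullet(Z)$. So Lemma \ref{H1} proves (1).

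For (2), let $r$ be a geometric lift of $\rho_\ell$. Suppose first that $\rho$ has some lift $\tilde{\rho}$ on $\mc{P}_F$. The ratio of $r$ and $\tilde{\rho}_\ell$ is a geometric homomorphism $\gal{F} \to Z(\Qlb)$, so it is the realization of a homomorphism $\mc{T}_F \to Z$. Twisting $\tilde{\rho}$ by it, we get $\tilde{\rho}_\ell= r$.

In general, this applies over $F'= F(\sqrt{-1})$ and gives a lift $\tilde{\rho}'$ on $\mc{P}_{F'}$ with realization $r|_{\gal{F'}}$. For $\tau \in \gal{F}$, the homomorphism
\[
\Int(r(\tau)) \circ \tilde{\rho}' \circ \Int(s_\ell(\tau))^{-1}
\]
is another lift, over $\Qlb$, with the same realization. The two differ by a homomorphism $\mc{T}_{F'} \to Z$ with trivial realization, which is trivial. So the restriction of $\tilde{\rho}'$ to $\mc{P}_{\Fb}$ is a fixed point of $\mc{L}$. Therefore $\rho$ lifts, and we are in the previous case.
\endproof

The same conclusion holds for the lifts through isogenies studied in \cite{Win} and \cite{Noo}.

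\begin{cor}
Let $\rho$ be as in Theorem \ref{liftintro}, and let $H_1 \to H$ be a central isogeny. Every geometric lift of $\rho_\ell$ to $H_1$ is the realization of a lift of $\rho$ to $H_1$.
\end{cor}
\proof
Embed the kernel $Z_1$ in a torus $Z$, and apply Theorem \ref{liftintro}(2) to $H'= (H_1 \times Z)/Z_1$. The composite of the resulting lift with $H' \to Z/Z_1$ factors through $\mc{T}_F$ and has trivial realization. So it is trivial, and the lift lands in $H_1$.
\endproof

\begin{rmk}\label{parity}
By Lemma \ref{H1}, the obstruction group depends only on $F_{cm}$. An obstruction over a totally real field $F_0$ therefore survives in every extension $F$ with $F_{cm}= F_0$, even a totally imaginary one. This is why Theorem \ref{liftintro}(1) asks for an imaginary CM subfield.
\end{rmk}

\subsection{Coda}\label{coda}
Three limits of the method should be kept in mind. First, it moves a lift along a family from a fiber where one is known. It says nothing about a motive that lies in no such family, and the conjecture of \cite{Pat} remains open in general.

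Second, Proposition \ref{curve} needs the adjoint local system to be of geometric origin. We therefore obtain nothing for Shimura varieties of type $E_6$, $E_7$ or mixed type $D$.

Third, our projectors are motivated cycles. The classical Kuga--Satake correspondence for K3 surfaces has recently been shown to be algebraic \cite{OAI}. It would be very interesting to have algebraic projectors, or simply explicit varieties, for the half-spin motives of Example \ref{gross}.

\begin{thebibliography}{AGKRRV}

\bibitem[An92]{And92} Y.~Andr\'e, \textit{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[An96]{And} Y.~Andr\'e, \textit{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \textit{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

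\bibitem[BB66]{BB} W.~Baily and A.~Borel, \textit{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \textit{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bo72]{Bor} A.~Borel, \textit{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem[De71a]{Hodge2} P.~Deligne, \textit{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[De71b]{Del71} P.~Deligne, \textit{Travaux de Shimura}, S\'eminaire Bourbaki, exp. 389 (1971).

\bibitem[De79]{Del79} P.~Deligne, \textit{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem[DMOS]{DMOS} P.~Deligne, J.~S.~Milne, A.~Ogus and K.-y.~Shih, \textit{Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900 (1982).

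\bibitem[F{\ae}24]{Fae} J.~F{\ae}rgeman, \textit{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[FGV02]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \textit{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Ga15]{Gai} D.~Gaitsgory, \textit{Outline of the proof of the geometric Langlands conjecture for $GL_2$}, Ast\'erisque 370 (2015).

\bibitem[GLC]{GLC} D.~Gaitsgory, S.~Raskin et al., \textit{Proof of the geometric Langlands conjecture I--V}, preprints (2024).

\bibitem[Gr94]{Gro} B.~Gross, \textit{A remark on tube domains}, Math. Res. Lett. 1 (1994).

\bibitem[Mi83]{Mil83} J.~S.~Milne, \textit{The action of an automorphism of $\CC$ on a Shimura variety and a special point}, in Arithmetic and Geometry I, Progr. Math. 35 (1983).

\bibitem[Mi94]{Mil} J.~S.~Milne, \textit{Shimura varieties and motives}, Proc. Sympos. Pure Math. 55, part 2 (1994).

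\bibitem[No06]{Noo} R.~Noot, \textit{Lifting systems of Galois representations associated to abelian varieties}, J. Ramanujan Math. Soc. 21 (2006).

\bibitem[OAI26]{OAI} OpenAI, \textit{Algebraicity of Kuga--Satake correspondences for K3 surfaces}, preprint (2026).

\bibitem[Pa16]{Pat2} S.~Patrikis, \textit{Generalized Kuga--Satake theory and rigid local systems, II: rigid Hecke eigensheaves}, Algebra Number Theory 10 (2016).

\bibitem[Pa19]{Pat} S.~Patrikis, \textit{Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019); arXiv:1207.6724.

\bibitem[Sa65]{Sat} I.~Satake, \textit{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).

\bibitem[Se77]{Ser77} J.-P.~Serre, \textit{Modular forms of weight one and Galois representations}, in Algebraic Number Fields (Durham, 1975), Academic Press (1977).

\bibitem[Se94]{Ser} J.-P.~Serre, \textit{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, Proc. Sympos. Pure Math. 55, part 1 (1994).

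\bibitem[Wi95]{Win} J.-P.~Wintenberger, \textit{Rel\`evement selon une isog\'enie de syst\`emes de repr\'esentations galoisiennes $\ell$-adiques associ\'ees aux motifs}, Invent. Math. 120 (1995).

\bibitem[Zh19]{Zha} Z.~Zhang, \textit{On motivic realizations of the canonical Hermitian variations of Hodge structure of Calabi--Yau type over type $D^{\mathbb{H}}$ domains}, Canad. Math. Bull. 62 (2019).

\end{thebibliography}

\end{document}
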